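\documentclass[12pt,oneside]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{question}{Question}

\begin{document}
\title{Eliminating parity gates from formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
For a Boolean function computed by a formula with $n$ leaves and arbitrary binary gates, we are interested in the number of leaves needed when only the gates $\wedge,\vee,\neg$ are allowed. Khrapchenko showed in 1971 that $n^2$ leaves may be necessary, and Pratt showed in 1975 that $O(n^{\log_3 10})$ leaves are sufficient, where $\log_3 10=2.095\dots$. In this paper, we close the gap by proving that $\frac{27}{16}n^2$ leaves are always sufficient. The proof keeps the function as an unevaluated sum modulo $2$, whose terms are placed in blocks of dyadic widths. We also pose a question on the best constant.
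\end{abstract}
\maketitle

\section{Introduction}
Given a Boolean function, the size of its smallest circuit changes by only a constant factor when we change from one finite complete set of gates to another. The situation is different for formulas. To replace a gate $x\oplus y$ by $(x\wedge\neg y)\vee(\neg x\wedge y)$ we have to write both inputs twice, and these duplications multiply along the formula. In this paper, their total cost will be shown to be at most quadratic.

A \emph{formula} is a rooted binary tree whose leaves are literals (variables or negated variables) and whose inner vertices are gates, each computing a Boolean function of its two inputs. It is a \emph{De Morgan formula} if every gate is $\wedge$ or $\vee$. Let $B(f)$ denote the least number of leaves in a formula for $f$, and let $L(f)$ denote the least number of leaves in a De Morgan formula for $f$. For a constant function $f$ we set $B(f)=L(f)=0$.

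The parity of $n$ variables has $B(f)=n$, while $L(f)\ge n^2$ by a theorem of Khrapchenko \cite{khrapchenko}. In the other direction, Pratt \cite{pratt} proved that
\[
L(f)=O\bigl(B(f)^{\log_3 10}\bigr)
\]
for every $f$. To our knowledge, neither exponent has been improved since then. (See \cite{wegener,jukna} for the background on formula size.) The gap is closed by the following result.

\begin{theorem}
\label{thm:main}
For every Boolean function $f$,
\[
L(f)\le \frac{27}{16}B(f)^2.
\]
\end{theorem}

Together with Khrapchenko's bound, this determines the cost of the change of basis up to a factor less than $2$.

\begin{corollary}
For every $n\ge 1$,
\[
n^2\le \max\{L(f): B(f)\le n\}\le \frac{27}{16}n^2.
\]
\end{corollary}

The number $\log_3 10$ reflects a rounding problem. A sum modulo $2$ of two terms takes $4$ copies of the terms, but a sum of three terms takes $10$ copies rather than $9$. In one long sum this loss is paid only once, and Yablonskii \cite{yablonskii} obtained formulas with at most $\frac98n^2$ leaves for the parity of $n$ variables. However, when short sums alternate with conjunctions, the loss may be paid at every level. We avoid this by carrying the sums through the conjunctions without evaluating them. The structure that we carry is introduced next.

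It is convenient to work with $\ell(f)=\frac89L(f)$. By De Morgan's laws we have $\ell(\neg f)=\ell(f)$, and the obvious formulas give
\begin{align}
\ell(f\wedge g)&\le \ell(f)+\ell(g),\label{eq:and}\\
\ell(f\oplus g)&\le 2\ell(f)+2\ell(g),\label{eq:xor}\\
\ell\bigl((g\wedge f_1)\vee(\neg g\wedge f_0)\bigr)&\le 2\ell(g)+\ell(f_1)+\ell(f_0).\label{eq:select}
\end{align}

A \emph{scale} is a set $\{\sigma 2^j: j\in\mathbb Z\}$ for a real $\sigma>0$. Given a scale, a \emph{block} is a pair $(P,s)$ of a Boolean function $P$ and an element $s$ of the scale. We call
\[
s,\qquad \frac{\ell(P)}{s},\qquad s+\frac{\ell(P)}{s}
\]
the \emph{width}, the \emph{load} and the \emph{weight} of the block, respectively. A \emph{list} is a finite family of blocks $(P_1,s_1),\dots,(P_m,s_m)$ in the same scale. Its width, load and weight are the sums of those of its blocks, and its \emph{value} is $P_1\oplus\dots\oplus P_m$. The empty list has value $0$. A list \emph{represents} $f$ if its value is $f$ or $\neg f$.

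Two blocks $(P,s)$ and $(Q,s)$ of the same width can be \emph{merged} into the block $(P\oplus Q,2s)$. This preserves the value and the width of the list, and by \eqref{eq:xor} it does not increase the load. The following form of Kraft's inequality \cite{kraft} is a consequence.

\begin{proposition}
\label{prop:kraft}
If a list has value $P$, load $c$ and width at most $s$, where $s$ belongs to the scale, then
\[
\ell(P)\le sc.
\]
\end{proposition}

Indeed, as long as there are at least two blocks, consider a narrowest one. If another block has the same width, merge the two. Otherwise, double its width. Doubling does not increase the load, and the width of the list stays at most $s$, since $s$ and all the other widths are multiples of the doubled width. We end with a single block $(P,s')$ such that $s'\le s$ and $\ell(P)/s'\le c$. (The case of the empty list is trivial.)

A block $(P,s)$ is said to be \emph{regular} if $s^2/2\le \ell(P)\le 2s^2$, that is, if its load is between half its width and twice its width.

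\begin{proposition}
\label{prop:single}
In every scale, every function $f$ is represented by a list of weight at most $3\sqrt{\ell(f)/2}$.
\end{proposition}

For a constant $f$, we take the empty list. Otherwise, the scale has an element $s$ between $\sqrt{\ell(f)/2}$ and $\sqrt{2\ell(f)}$, and we take the single block $(f,s)$. Its weight is a convex function of $s$, which equals $3\sqrt{\ell(f)/2}$ at both ends of the interval.

In particular, a literal is represented with weight at most $2$, which is the reason for the factor $\frac89$. Weights add up under $\oplus$, as we can just take the union of two lists. We will show that they add up under $\wedge$ as well, which gives the following stronger form of Theorem \ref{thm:main}.

\begin{theorem}
\label{thm:lists}
For every Boolean function $f$ with $B(f)=n$,
\begin{enumerate}
\item[(a)] in every scale, $f$ is represented by a list of weight at most $2n$;
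\item[(b)] $\ell(f)\le \frac32n^2$.
\end{enumerate}
\end{theorem}

Part (b) is Theorem \ref{thm:main}, since $\frac98\cdot\frac32=\frac{27}{16}$. The two parts are proved together, and each is needed for the other.

To take the conjunction of a function $g$ with a list, we could distribute $g$ over all the blocks, but a copy of $g$ in a narrow block adds a large load. Instead, if $R$ is the value of the narrow blocks and $P$ is the function in the widest block, we can use the identity
\begin{equation}
\label{eq:key}
g\wedge(P\oplus R)=\bigl((g\wedge P)\vee(\neg g\wedge R)\bigr)\oplus R.
\end{equation}
It leaves the narrow blocks untouched, and puts the correction in the widest block, where it is the cheapest.

Although the exponent is now known, the constant is not. Yablonskii's bound suggests the following question.

\begin{question}
Is it true that $L(f)\le\frac98B(f)^2$ for every $f$?
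\end{question}

We give the proof of Theorem \ref{thm:lists} in Section \ref{sec:proof}, and the proofs of the lemmas it uses in Section \ref{sec:lemmas}. Section \ref{sec:discussions} discusses a consequence for lower bounds and the limits of the method.

\section{Proof of Theorem \ref{thm:lists}}
\label{sec:proof}

A gate that depends on both of its inputs $x,y$ is either a \emph{parity gate} $x\oplus y\oplus\varepsilon$ or a \emph{conjunction gate}
\[
\bigl((x\oplus\alpha)\wedge(y\oplus\beta)\bigr)\oplus\varepsilon,
\]
for some $\alpha,\beta,\varepsilon\in\{0,1\}$. The other gates can be removed without adding leaves, and so can constant inputs. In particular, a smallest formula has gates of these two kinds only. Also, if we replace some disjoint subformulas with $m$ leaves in total by constants in a formula with $n$ leaves, the resulting function $f'$ has $B(f')\le n-m$.

We need four lemmas, whose proofs are postponed to Section \ref{sec:lemmas}. The first one is a normal form.

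\begin{lemma}
\label{lem:normal}
If a list represents $f$, then $f$ is represented in the same scale by a list of no greater weight whose blocks are regular and have distinct widths.
\end{lemma}

The second one handles conjunctions.

\begin{lemma}
\label{lem:conjunction}
Let $0<a\le h$. If $\ell(g)\le\frac32a^2$ and $H$ is represented by a list of weight at most $2h$, then $g\wedge H$ is represented in the same scale by a list of weight at most $2(a+h)$.
\end{lemma}

The third one evaluates a list in which no block carries most of the weight.

\begin{lemma}
\label{lem:evaluate}
Let $N>0$, and suppose the scale contains $\frac23N$. If $f$ is represented by a list of weight at most $2N$ whose blocks are regular and have weight at most $\frac32N$ each, then $\ell(f)\le\frac43N^2$.
\end{lemma}

The last one divides a formula along a path, as is done in the depth reductions of Spira \cite{spira} and Brent \cite{brent}.

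\begin{lemma}
\label{lem:path}
If $B(f)=n\ge2$, then there are integers $v,\gamma$ with
\[
\tfrac38n<v\le\tfrac34n,\qquad 0\le\gamma\le n-v,
\]
and functions $g,V,E,f_1,f_0$ with
\[
B(g)\le\gamma,\quad B(V)\le v,\quad B(E)\le n-v,\quad B(f_1)\le n-\gamma,\quad B(f_0)<\tfrac14n,
\]
such that
\[
f=(g\wedge V)\oplus E=(g\wedge f_1)\vee(\neg g\wedge f_0).
\]
\end{lemma}

We now prove Theorem \ref{thm:lists} by induction on $n$. The case $n=0$ is trivial. For $n=1$, the function is a literal, so $\ell(f)=\frac89$, and (a) follows from Proposition \ref{prop:single}. Let $n\ge2$, and suppose both parts hold for all functions $f'$ with $B(f')<n$.

For (a), fix a scale and take a smallest formula for $f$. Let the two branches of the root have $a$ and $h$ leaves, where $1\le a\le h$ and $a+h=n$. If the root is a parity gate, the union of the lists given by (a) for the two branches represents $f$ and has weight at most $2n$. If the root is a conjunction gate, then $f$ or $\neg f$ equals $g\wedge H$ for some $g,H$ with $B(g)\le a$ and $B(H)\le h$. We apply (b) to $g$ and (a) to $H$, and conclude by Lemma \ref{lem:conjunction}.

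For (b), take the numbers and the functions of Lemma \ref{lem:path}. Note that $\gamma\le n-v<\frac58n$.

Suppose $\gamma\ge n/30$. The induction hypothesis applies to $g,f_1,f_0$. Writing $y=\gamma/n$, we obtain from \eqref{eq:select} that
\[
\ell(f)\le\frac32\Bigl(2\gamma^2+(n-\gamma)^2+\frac{n^2}{16}\Bigr)=\frac32n^2\Bigl(1+3y^2-2y+\frac1{16}\Bigr).
\]
The convex function $3y^2-2y+\frac1{16}$ equals $-\frac1{1200}$ at $y=\frac1{30}$ and $-\frac1{64}$ at $y=\frac58$, so it is negative in between. It follows that $\ell(f)\le\frac32n^2$.

Suppose $\gamma<n/30$. Then
\[
B(g\wedge V)\le v+\gamma<\tfrac{47}{60}n,\qquad B(E)\le n-v<\tfrac58n.
\]
Let $N=\frac{21}{20}n$, and take the scale that contains $\frac23N$. By the induction hypothesis and Lemma \ref{lem:normal}, the functions $g\wedge V$ and $E$ are represented in this scale by lists of regular blocks, with weights at most $2(v+\gamma)$ and $2(n-v)$, respectively. The union of the two lists represents $f$, and its weight is at most
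\[
2(n+\gamma)<2N.
\]
Each of its blocks comes from one of the two lists, and hence has weight less than $\frac{47}{30}n<\frac32N$. By Lemma \ref{lem:evaluate},
\[
\ell(f)\le\frac43N^2=\frac{147}{100}n^2<\frac32n^2.
\]
This completes the induction.

\section{Proofs of the lemmas}
\label{sec:lemmas}

If we divide all widths by some $s>0$ and the function $\ell$ by $s^2$, then all loads and weights are divided by $s$. Regularity, the inequalities \eqref{eq:and}--\eqref{eq:select} and both propositions are preserved, and we use no other property of $\ell$. This \emph{rescaling} lets us assume that a chosen element of the scale is $1$, so that the scale consists of the powers of $2$.

\begin{proof}[Proof of Lemma \ref{lem:normal}]
A block with a constant function can be deleted. Consider any other block $(P,s)$. If $\ell(P)>2s^2$, doubling $s$ changes the weight by $s-\ell(P)/(2s)<0$. If $\ell(P)<s^2/2$, halving $s$ changes the weight by $\ell(P)/s-s/2<0$. Finitely many doublings, or finitely many halvings, make the block regular. When all blocks are regular and two of them have the same width, merge these two and start again. The process stops since each merge reduces the number of blocks.
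\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:conjunction}]
Denote $A=\ell(g)\le\frac32a^2$. By Lemma \ref{lem:normal}, we can assume that the blocks in the list for $H$ are regular and have distinct widths. If the list is empty, then $g\wedge H$ is $0$ or $g$, and Proposition \ref{prop:single} gives a list of weight at most $\frac32\sqrt3\,a<2(a+h)$.

Otherwise, by negating the function in one block if necessary, we can assume that the value of the list is exactly $H$. Rescale so that the widest block has width $1$, dividing $a$ and $h$ by the same factor as the widths. The width $p$ of the list satisfies $1\le p<2$, and the widths of the blocks are the terms of the binary expansion of $p$. By regularity, every sublist has load at most twice its width.

If $a\ge2$, then Proposition \ref{prop:kraft} gives $\ell(H)\le2\cdot2p<8\le2a^2$, so $\ell(g\wedge H)\le\frac72a^2$. By Proposition \ref{prop:single}, the function $g\wedge H$ is represented with weight at most
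\[
\tfrac32\sqrt7\,a<4a\le2(a+h).
\]

It remains to consider $a<2$. We will turn the list for $H$ into a list for $g\wedge H$ while increasing the weight by at most $2a$.

Given $\delta\in\{1,\frac12,\frac14,\dots\}$, write $p=q+r$, where $q$ is a multiple of $\delta$ and $0\le r<\delta$. Call a block \emph{wide} if its width is at least $\delta$, and \emph{narrow} otherwise. The wide blocks have total width $q$ and the narrow blocks have total width $r$. Let $R$ be the value of the narrow blocks. By Proposition \ref{prop:kraft},
\begin{equation}
\label{eq:remainder}
\ell(R)\le2\delta r.
\end{equation}
For a number $x$ that is a finite sum of distinct powers of $2$, let $D(x)$ be the sum of the reciprocals of these powers. For example,
\[
D(1)=1,\quad D(\tfrac54)=5,\quad D(\tfrac32)=3,\quad D(\tfrac74)=7,\quad D(2)=\tfrac12.
\]
We have two constructions for each $\delta$.

In the first construction, we replace all the narrow blocks by the single block $(R,\delta)$, and then merge blocks until the widths are distinct. By Proposition \ref{prop:kraft}, the load does not increase. The widths are now the terms of the binary expansion of $q+\delta$. We then replace every block $(P,s)$ by $(g\wedge P,s)$. The new list has value $g\wedge H$, and by \eqref{eq:and} the weight has increased by at most
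\[
U_\delta=\delta-r+D(q+\delta)A.
\]

In the second construction, we leave the narrow blocks as they are. We replace the widest block $(P,1)$ by
\[
\bigl((g\wedge P)\vee(\neg g\wedge R),\,1\bigr),
\]
and every other wide block $(Q,s)$ by $(g\wedge Q,s)$. By \eqref{eq:key}, the new list has value $g\wedge H$. By \eqref{eq:and} and \eqref{eq:select}, the weight has increased by at most
\[
M_\delta=(D(q)+1)A+\ell(R).
\]

It suffices to show that one of the numbers $U_\delta,M_\delta$ is at most $2a$. For this, it is enough that some weighted mean of them is at most $2a$.

If $a\le\frac1{16}$, choose $\delta\le\frac18$ such that $\delta/4\le a\le\delta/2$. Since $D(q)+1\le2/\delta$, it follows from \eqref{eq:remainder} that
\[
M_\delta\le\frac{3a^2}{\delta}+2\delta^2\le\frac{3a^2}{\delta}+\frac\delta4.
\]
The right side is convex in $a$, and it is at most $2a$ at both $a=\delta/4$ and $a=\delta/2$. Therefore, $M_\delta\le2a$.

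For $\frac1{16}\le a\le2$, we use the following estimates. In the first three, the terms in $r$ cancel after \eqref{eq:remainder} is applied.
\begin{align*}
\tfrac13(2M_{1/4}+U_{1/4})&\le
\begin{cases}
5A+\frac1{12}&\text{if } p<\frac32,\\
\frac{11}2A+\frac1{12}&\text{if } p\ge\frac32,
\end{cases}\\
\tfrac12(M_{1/2}+U_{1/2})&\le
\begin{cases}
\frac52A+\frac14&\text{if } p<\frac32,\\
\frac94A+\frac14&\text{if } p\ge\frac32,
\end{cases}\\
\tfrac12(M_{1/2}+U_1)&\le\tfrac54A+\tfrac12\quad\text{if } p<\tfrac32,\\
U_{1/2}&=3A+\tfrac32-p\quad\text{if } p<\tfrac32,\\
U_1&=\tfrac12A+2-p,\\
M_{1/2}&\le2A+\tfrac5{16}\quad\text{if } p<\tfrac{11}8.
\end{align*}
In the first estimate, the coefficient of $A$ is $3,5,5,\frac{11}2$ for $q=1,\frac54,\frac32,\frac74$, respectively. The last estimate needs $\ell(R)\le\frac5{16}$ for $\delta=\frac12$ and $r<\frac38$. If there is no block of width $\frac14$, then $r<\frac14$, and Proposition \ref{prop:kraft} gives $\ell(R)\le\frac14\cdot2r<\frac18$. If there is such a block $(Q,\frac14)$, then $\ell(Q)\le\frac18$ by regularity. The remaining narrow blocks have total width less than $\frac18$, so their value $R'$ has $\ell(R')\le\frac18\cdot\frac14$. Hence $\ell(R)\le2\ell(Q)+2\ell(R')\le\frac5{16}$.

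Substituting $A\le\frac32a^2$ gives the table below. Its last column lists the values of $2a$ minus the bound at the two ends of the range of $a$.
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|c|c|c|c|c}
&p&a&\text{mean}&\text{bound}&\text{differences}\\\hline
1&[1,\frac32)&[\frac1{16},\frac15]&\frac13(2M_{1/4}+U_{1/4})&\frac{15}2a^2+\frac1{12}&\frac{19}{1536},\ \frac1{60}\\
2&[1,\frac32)&[\frac15,\frac13]&\frac12(M_{1/2}+U_{1/2})&\frac{15}4a^2+\frac14&0,\ 0\\
3&[1,\frac{11}8)&[\frac13,\frac25]&M_{1/2}&3a^2+\frac5{16}&\frac1{48},\ \frac3{400}\\
4&[1,\frac{11}8)&[\frac25,\frac23]&\frac12(M_{1/2}+U_1)&\frac{15}8a^2+\frac12&0,\ 0\\
5&[1,\frac{11}8)&[\frac23,2]&U_1&\frac34a^2+1&0,\ 0\\
6&[\frac{11}8,\frac32)&[\frac13,\frac4{11}]&U_{1/2}&\frac92a^2+\frac18&\frac1{24},\ \frac7{968}\\
7&[\frac{11}8,2)&[\frac4{11},2]&U_1&\frac34a^2+\frac58&\frac3{968},\ \frac38\\
8&[\frac32,2)&[\frac1{16},\frac3{16}]&\frac13(2M_{1/4}+U_{1/4})&\frac{33}4a^2+\frac1{12}&\frac{29}{3072},\ \frac5{3072}\\
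9&[\frac32,2)&[\frac3{16},\frac4{11}]&\frac12(M_{1/2}+U_{1/2})&\frac{27}8a^2+\frac14&\frac{13}{2048},\ \frac{15}{484}
\end{array}
\]
All the differences are nonnegative and all the bounds are convex in $a$, so each bound is at most $2a$ on its whole range. The interval $[\frac1{16},2]$ is covered by rows $1$ to $5$ when $p<\frac{11}8$, by rows $1,2,6,7$ when $\frac{11}8\le p<\frac32$, and by rows $7,8,9$ when $p\ge\frac32$. The conclusion follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:evaluate}]
Rescale so that $\frac23N=1$. The list now has weight at most $3$, each block has weight at most $\frac94$, and we have to show that $\ell(f)\le3$.

Let $p$ be the width and $c$ the load of the list. We have $p+c\le3$, and $p/2\le c\le2p$ by regularity. Hence $p\le2$ and $c\le2$. If $p\le1$, Proposition \ref{prop:kraft} gives $\ell(f)\le c\le2$. If $p\ge\frac32$, it gives $\ell(f)\le2c\le3$. So we can assume $1<p<\frac32$.

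Suppose there is a block $(P,1)$, and denote $d=\ell(P)$, so that $1+d\le\frac94$. The other blocks have total width less than $\frac12$ and total weight at most $2-d$. By regularity, their load $c'$ is at most $\frac23(2-d)$. Their value $R$ has $\ell(R)\le c'/2$ by Proposition \ref{prop:kraft}. It follows from \eqref{eq:xor} that
\[
\ell(f)\le2d+c'\le\tfrac43(1+d)\le3.
\]

Suppose now that every block has width at most $\frac12$. If we add up the widths in nonincreasing order, each partial sum is a multiple of the next width, so the partial sums take the values $\frac12$ and $1$. This divides the list into three sublists $X,Y,Z$ of widths $\frac12,\frac12,p-1$. Let their loads be $c_X,c_Y,c_Z$, where we can assume $c_X\ge c_Y$. Apply Proposition \ref{prop:kraft} to $X$ with $s=\frac12$, and to the union of $Y$ and $Z$ with $s=1$. Together with \eqref{eq:xor} and $c_Z\le2(p-1)$, we obtain
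\[
\ell(f)\le c_X+2c_Y+2c_Z\le\tfrac32c+\tfrac12c_Z\le\tfrac32(3-p)+(p-1)=\tfrac12(7-p)<3.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:path}]
Take a smallest formula for $f$. Starting from the root, keep moving to a child with the most leaves, and stop at the first vertex $w$ whose subformula has at most $\frac34n$ leaves. Such a vertex exists since $n\ge2$, and it is not the root. Let $V$ be the function computed at $w$, let $v$ be the number of leaves of its subformula, and let $u$ be the parent of $w$. The subformula at $u$ has more than $\frac34n$ leaves, hence $v>\frac38n$.

Consider a conjunction gate on the path from the root to $u$, with $u$ included. It can be written as $((x\oplus\alpha)\wedge G)\oplus\varepsilon$, where $x$ is the input that comes from the path to $w$, and $G$ is the function computed by the other input or its negation. Call $G$ the \emph{guard} of the gate. The guards come from disjoint subformulas, which are also disjoint from the subformula at $w$. Let $\gamma\le n-v$ be their total number of leaves, and let $g$ be the conjunction of all the guards, with $g=1$ if there is none. Then $B(g)\le\gamma$.

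Over the field with two elements, each gate on the path is an affine function of its input $x$. The coefficient of $x$ is $1$ for a parity gate, and it is the guard for a conjunction gate. Composing these functions gives
\[
f=(g\wedge V)\oplus E,
\]
where $E$ is obtained by replacing the subformula at $w$ by $0$. Hence $B(E)\le n-v$.

Let $f_1$ be obtained by replacing the subformula of each guard by the constant that makes the guard equal to $1$. Then $B(f_1)\le n-\gamma$, and $f=f_1$ whenever $g=1$.

Let $f_0$ be obtained by replacing the subformula at $u$ by a constant, so that $B(f_0)<\frac14n$. If $u$ is a conjunction gate, the constant is the output of $u$ when its guard is $0$. Otherwise, the constant is arbitrary. On an input with $g=0$, some guard is $0$. If it is the guard of $u$, then $u$ outputs the chosen constant. If it is the guard of a gate above $u$, then the output of $u$ does not affect the result. In both cases $f=f_0$.
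\end{proof}

\section{Further discussion}
\label{sec:discussions}

Theorem \ref{thm:main} can be read as a way to transfer lower bounds, namely
\[
B(f)\ge\sqrt{\tfrac{16}{27}L(f)}.
\]
Nechiporuk \cite{nechiporuk} gave an explicit function of $m$ variables for which $B(f)$ has order at least $m^2/\log m$. To go beyond this bound by way of De Morgan formulas, it now suffices to have $L(f)$ growing faster than $m^4/\log^2m$, whereas Pratt's theorem asks for the exponent $2\log_310=4.19\dots$. The nearly cubic bound of H\aa stad \cite{hastad} is still too small for this purpose.

The two parts of Theorem \ref{thm:lists} have to fit closely. Part (a) and Proposition \ref{prop:kraft} alone give only $\ell(f)\le2n^2$: a list of width $p$ and load $c$ with $p+c\le2n$ has $pc\le n^2$, and rounding $p$ up to an element of the scale may cost a factor $2$. This constant cannot be fed back into our proof of Lemma \ref{lem:conjunction}, where several rows of the table are tight for the constant $\frac32$. Lemmas \ref{lem:evaluate} and \ref{lem:path} are there to recover the difference, and the freedom to choose the scale is used for that. We have not tried to optimize the final constant $\frac{27}{16}$.

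Finally, the argument concerns size only, and it makes no claim on the depth of the resulting formula. It is also specific to gates with two inputs, as it relies on every gate being affine in one input with a coefficient that is either $1$ or, up to negation, the other input. We leave open the corresponding exponents for gates with three or more inputs.

\end{document}
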